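\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{pf}{\par\noindent{\em Proof: }}{\hfill$\Box$\par\medskip}
\newenvironment{pfc}{\par\noindent{\em Proof of Claim: }}{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\Fi}{F_\infty}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\XX}{\mathcal X}
\newcommand{\m}{\mathfrak m}
\newcommand{\bx}{\mathbf x}
\newcommand{\ba}{\mathbf a}
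\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trd}{trdeg}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Ore modules and the Zilber--Pink conjecture]{Contractive Ore modules and the Zilber--Pink conjecture for the Carlitz module}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We view a field of positive characteristic, normed by a valuation or by a height, as a module over the Ore ring of Frobenius operators, and we complete this module. We deduce the Zilber--Pink conjecture for subvarieties of arbitrary dimension in powers of the Carlitz module, over any field of generic characteristic.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be an algebraically closed field containing $\F_q(\theta)$, and let $C$ be the Carlitz module, that is, the additive group on which $T\in A=\F_q[T]$ acts by $x\mapsto\theta x+x^q$. A subvariety of $C^n$ is \emph{special} if it is a torsion translate of a connected algebraic $A$-submodule. Given an irreducible $X\subseteq C^n$, an irreducible $Y\subseteq X$ is \emph{atypical} if it lies in a special $H$ with $\dim Y>\dim X-\codim H$. The conjecture of Zilber \cite{Zi}, Bombieri--Masser--Zannier \cite{BMZ} and Pink \cite{Pi}, transposed from the multiplicative group to $C$, predicts that $X$ has only finitely many maximal atypical subvarieties. In \cite{De}, Denis proposed analogues of the Manin--Mumford and Mordell--Lang conjectures for Drinfeld modules. Scanlon proved the first (\cite{Sc}), and cases of the second are due to Ghioca and Tucker (\cite{Gh}, \cite{GT}). In \cite{BM}, Brownawell and Masser formulated the Zilber--Pink statement for curves in $C^n$ and proved it for $n=3$; see \cite{BNS} for a recent account. In characteristic zero we mention \cite{Ma}, \cite{Ha} and \cite{HP}, and the announcement \cite{OAI} for abelian varieties over $\overline\Q$, which we do not use. Here we prove the conjecture for all $n$, all $K$, and all $X$, with no restriction on the dimension of $X$ and no non-degeneracy hypothesis (Corollary \ref{ZP}). Perturbations by points of small height are also allowed (Theorem \ref{main}). The proof is not effective, and we do not treat Drinfeld modules of higher rank.

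We take a point of view from B\'elair and Point \cite{BP}. They regard a valued field as a module over the Ore ring of a contractive Frobenius, and replace equations by congruences modulo balls. We do the same with a height in place of the valuation, and pass to the completion. There $C$ is conjugate to the Frobenius, by a series which goes back to Drinfeld and J.-K. Yu (\cite{Yu}, \cite{Zy}). Two things follow. Relations with coefficients in $A$ converge to relations with coefficients in $\F_q((1/T))$. And coordinates of very different heights can be brought to a common height by powers of the Frobenius, at the price of replacing $\theta$ by several independent parameters. The conjecture thereby becomes a bound for the number of relations in terms of a transcendence degree (Corollaries \ref{const} and \ref{var}).

Some other ideas are borrowed. The use of Siu's inequality together with compactness of a space of relations is Habegger's (\cite{Ha}); real coefficients are also central in \cite{DM}. Our height fields are globally valued fields in the sense of \cite{BDHS}. The auxiliary Proposition \ref{Ax} is a statement of Ax--Schanuel type, and its reduction to subgroups follows the pattern of \cite{Ax} (see \cite{Ko} for positive characteristic). Lemma \ref{predim} is a predimension argument in the style of Hrushovski and Zilber.

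We refer to \cite{Go} for the Carlitz module, and to \cite{BGR}, \cite{Be} for non-archimedean geometry.

\section{Ore series and the Carlitz module}

Let $q$ be a power of the prime $p$; all fields contain $\F_q$. Put $F=\F_q(T)$, $\pi=1/T$, $\Fi=\F_q((\pi))$, $U_N=1+\pi^{N+1}\F_q[[\pi]]$ and $U=U_0$. Let $\tau$ be the map $x\mapsto x^q$. For an element $\theta$ of a field, $C^\theta$ is the additive group with the action $a\mapsto\phi_a$ of $A$ given by $\phi_T=\theta+\tau$.

Let $\Omega$ be an algebraically closed field and $\sigma$ the inverse of $x\mapsto x^p$. We denote by $\Delta=\Omega((\sigma))$ the skew field of series $\sum_{l\ge l_0}\sigma^lb_l$, with coefficients written on the right and $b\sigma=\sigma b^p$. Let $\D$ be the skew subfield generated by $\Omega$ and $\sigma$. Laurent polynomials in $\sigma$ act on $\Omega$. We embed $\Fi$ in $\Delta$ by $T\mapsto\tau$.

\begin{definition}
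A \emph{frame} over $\theta\in\Omega$ is a series $\omega=\sum_{l\ge0}\omega_l\pi^l\in\Omega[[\pi]]$ with
\[
\omega_0=1,\qquad \omega_{l+1}-\omega_{l+1}^{1/q}=\theta\omega_l .
\]
We attach to it the operator $w=\sum_l\tau^{-l}\omega_l\in\Delta$.
\end{definition}

The equations say that taking $q$-th roots of the coefficients multiplies $\omega$ by $1-\theta\pi$. So the frames over $\theta$ are the $\mu\omega$ with $\mu\in U$, and the operator of $\mu\omega$ is $\mu w$. Frames modulo $\pi^{N+1}$ form an \'etale cover of the $\theta$-line with group $U/U_N$.

\begin{lemma}\label{frame} {\rm (Cf. \cite{Zy}.)}
We have $w\phi_a=aw$ for $a\in A$, and $w^{-1}=\sum_{l\ge0}u_l\tau^{-l}$ with $u_l$ separable over $\F_q(\theta)$. If $\theta$ is transcendental over an algebraically closed field $\kappa$, the coefficients of $\omega$ generate an extension of $\kappa(\theta)$ with Galois group $U$.
\end{lemma}
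\begin{pf}
Comparing coefficients gives $w\phi_T=\tau w$, and then $u_0=1$ and $u_{l+1}-u_{l+1}^q=\theta u_l$. In the cover of the line over $\F_q$, the Frobenius element at a monic prime $P$ is the inverse of $\pi^{\deg P}P(T)$. These elements generate $U/U_N$, and the one at $P=T$ is trivial. So the cover is connected and has a rational point, hence is geometrically connected.
\end{pf}

\begin{notation}
We will work with products $G=\prod_{j\in J}(C^{\theta_j})^{n_j}$, where $J\subset\mathbb N$ is finite, the $\theta_j$ are algebraically independent over $\F_q$, and a frame is fixed over each $\theta_j$. Put $n=\sum n_j$. The coordinates are thus divided into \emph{blocks}, and we write $x=(x_1,\dots,x_n)=(\bx_j)_{j\in J}$. On a coordinate of block $j$, the symbols $\phi$, $\omega$, $w$ refer to $\theta_j$. We also write $w$ for the corresponding diagonal matrix.

A vector of $\Fi^n$ is \emph{pure} if it is supported on one block. A subspace of $\Fi^n$ is \emph{split} if it is spanned by pure vectors, and \emph{rational} if it is spanned by pure vectors of $A^n$. For a pure $e\in A^n$ put $\phi_e(x)=\sum\phi_{e_i}(x_i)$. If $E$ is rational, a pure basis of $E\cap A^n$ defines a surjection $\phi_E$ of $G$ onto a product of the same kind. Since $E\cap A^n$ is a direct summand, $\ker\phi_E$ is also of this kind. For $X\subseteq G$ irreducible, let $r_X(E)=\dim\phi_E(X)$.
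\end{notation}

The following description of submodules is well known.

\begin{lemma}\label{sub}
Let $R\subseteq\D^n$ be a left subspace which is stable under the projections onto the blocks and under right multiplication by the $\phi_a$. Then $R$ is spanned by the rows of $\phi_E$ for some rational $E$. In particular, the connected algebraic submodules of $C^n$ are the $\ker\phi_E$.
\end{lemma}
\begin{pf}
We may assume that there is one block. A non-zero entry $f$ of the reduced echelon basis of $R$ commutes with $\phi(A)$. Expand $f$ in increasing powers of $\sigma^{-1}$. Since $\theta$ is transcendental, the lowest exponent is $0$. Hence the minimal additive polynomial $Q$ for which $Qf$ is a polynomial is separable. Its kernel is a finite $A$-module, so $\phi_bf$ is a polynomial for some $b\ne0$. It is then an endomorphism of $C$, and so lies in $\phi(A)$.
\end{pf}

\section{Completed valued modules}

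By a \emph{valued field} we mean an algebraically closed field which is complete for a non-trivial non-archimedean absolute value. We always choose valued fields with countable value group, and we put $h(x)=\log\max(1,|x|)$ on them.

\begin{definition}
Take a family of algebraic closures of function fields in one variable over algebraically closed fields, each with a positive multiple $h_i$ of its Weil height, and an ultrafilter. The elements of the ultraproduct for which $h=\lim h_i$ is finite form an algebraically closed field. We call it a \emph{height field}. Its \emph{constants} are the elements with $h=0$; they form an algebraically closed subfield.
\end{definition}

Let $\LL$ be a valued field or a height field. Then $h(x+y)$ and $h(xy)$ are at most $h(x)+h(y)$, and $h(x^q)=qh(x)$. Let $V(\LL)$ be the separated completion of $(\LL,+)$ for $h$, with norm $\|\cdot\|$. For a valued field this is the completion of $\LL$ modulo its unit ball, and the norm is ultrametric. Since $\tau^{-1}$ contracts, $V(\LL)$ is an $\Fi$-vector space with $T$ acting as $\tau$.

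\begin{lemma}\label{w}
The series $w(x)=\sum_l(\omega_lx)^{1/q^l}$ converges in $V(\LL)$. The map $w$ is additive, $w(\phi_a(x))=a\,w(x)$, and $\big|\,\|w(x)\|-h(x)\big|\le h(\theta)$.
\end{lemma}
\begin{pf}
It suffices to make the estimates at one place, and to sum over places. The defining equations give $h(\omega_l)\le lh(\theta)$, so the $l$-th term has norm at most $(lh(\theta)+h(x))/q^l$. This gives convergence, and the identity of Lemma \ref{frame} passes to the limit. If $h(x)>h(\theta)$, the term $l=0$ strictly dominates. Otherwise all terms have norm at most $h(\theta)$.
\end{pf}

Thus if $\theta$ is a constant of a height field, the kernel of $w$ is the field of constants. On $\overline{\kappa(\theta)}$, the number $\|w(x)\|$ is the canonical height $\hat h(x)=\lim q^{-m}h(\phi_{T^m}(x))$.

\begin{notation}
For $x\in G(\LL)$ and $a\in\Fi^n$ put $y_a(x)=\sum_ia_iw(x_i)\in V(\LL)$. We call $a$ a \emph{relation} of $x$ if $y_a(x)=0$. For $a\in\F_q[[\pi]]^n$, let $(a_i\omega)_l$ be the coefficient of $\pi^l$ in $a_i\omega$, and put
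\[
y_{a,N}(x)=\sum_{l\le N}\Big(\sum_i(a_i\omega)_l\,x_i\Big)^{1/q^l}\in\LL .
\]
This depends only on $a$ and the frames modulo $\pi^{N+1}$. Let $m$ bound all $h(\theta_j)$ and $h(x_i)$, and let $\epsilon_N=n\sum_{l>N}(l+1)q^{-l}$. Then, whatever the frames,
\begin{equation}\label{tail}
h(y_{a,N}(x))\le\epsilon_{-1}m,\qquad \|y_a(x)-y_{a,N}(x)\|\le\epsilon_Nm .
\end{equation}
Bases of subspaces of $\Fi^n$ are taken in $\F_q[[\pi]]^n$ whenever we truncate.
\end{notation}

Now let $\Omega$ be a valued field and $|\theta|>1$. Embed $\Fi$ in $\Omega$ by $T\mapsto\theta$. The Carlitz exponential is entire and surjective, with kernel $A\xi$, where $|\xi|=|\theta|^{q/(q-1)}$. Let $\log$ be its inverse near $0$. Put
\[
\RR=\Fi\xi,\qquad\Lambda=w\circ\exp,\qquad \Phi(r)=\max_{l\in\mathbb Z}\,q^{-l}\log(|\theta|^lr),\quad\Phi(0)=0 .
\]
The function $\Phi$ is continuous and strictly increasing. It plays the role of the function $\Upsilon^{-1}$ of \cite{BP}.

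\begin{lemma}\label{Lambda}
The map $\Lambda:\Omega\to V(\Omega)$ is $\Fi$-linear, and $\|\Lambda(z)\|=\Phi(\dist(z,\RR))$.
\end{lemma}
\begin{pf}
Here $|\omega_l|=|\theta|^l$, so $\Lambda$ is continuous at $0$. Being $A$-linear, it is $\Fi$-linear, and it kills $\RR$. As $\RR$ is locally compact, we may assume that $|z|=\dist(z,\RR)>0$. Multiplying by a power of $\pi$, we may assume that $z$ is small, so that $|\exp z-z|<|z|$. The largest norm of a term of $w(\exp z)$ is then $\Phi(|z|)$. It is attained only once, unless $|\theta^lz|^{q-1}=|\theta|$ for some $l$, in which case it is attained at $l$ and $l+1$. These two terms have a smaller sum only if $|\omega_l^qz^{q-1}+\omega_{l+1}|<|\omega_{l+1}|$, a condition which defines $q-1$ open discs of radius $|z|$. For a suitable $i$, the $q-1$ elements of $\F_q^\times\theta^i\xi$ have absolute value $|z|$ and are killed by $\Lambda$. So each of the discs contains one of them, and $z$ lies in none of the discs.
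\end{pf}

\begin{lemma}\label{Baker}
Let $K_1$ be a finite extension of $\kappa(\theta)$, with $\theta$ transcendental over $\kappa$. If the coordinates of $\gamma\in C^n(K_1)$ are $A$-linearly independent, then $\gamma$ has no non-zero relation in $V(\overline{K_1})$.
\end{lemma}
\begin{pf}
For a non-isotrivial rational map of degree at least $2$ over $K_1$, there is $\epsilon>0$ such that only finitely many $K_1$-points have canonical height at most $\epsilon$ (\cite[Theorem 1.6]{Ba}). This applies to $\phi_T$, whose multiplier at $0$ is not constant. Let $a\ne0$ be a relation. Since $(\Fi/A)^n$ is compact, infinitely many $e\in A^n$ lie within any given distance of $\Fi a$. The points $\phi_e(\gamma)$ are distinct and have small canonical height, a contradiction.
\end{pf}

\section{Volumes}

Let $k$ be algebraically closed and let $L/k$ be finitely generated, of transcendence degree $t$. For algebraically independent $g_1,\dots,g_t\in\overline L$ put
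\[
\deg(g_1,\dots,g_t)=[L(g):k(g)]\,/\,[L(g):L],
\]
and let the degree be $0$ for dependent elements. As a function of $g_1$, this is either zero or a multiple of the Weil height of $\overline L$ over $\overline{k(g_2,\dots,g_t)}$. So \eqref{tail} can be applied in each variable in turn. Given $\theta_j\in\overline L$, $x\in G(\overline L)$ and $a_1,\dots,a_t\in\F_q[[\pi]]^n$, write $y_i=y_{a_i}$ and $y_{i,N}=y_{a_i,N}$. Then
\[
\vol(a_1,\dots,a_t)=\lim_N\,\deg(y_{1,N}(x),\dots,y_{t,N}(x))
\]
exists. The error at step $N$ is at most $c\epsilon_N$, where $c$ depends only on $n$, $t$ and a bound for the degrees of $t$-tuples taken from the $\theta_j$ and $x_i$. The volume is unchanged by extension of $k$. If the $\theta_j$ lie in $k$ and $x$ is the generic point of $X\subseteq G$, we take $L=k(X)$ and write $\vol_X$.

\begin{lemma}\label{Siu}
Suppose that $L$ lies in a height field whose constants contain $k$, and that $a_1,\dots,a_t$ are relations of $x$. If $\vol(a_1,\dots,a_t)>0$, then $L$ consists of constants.
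\end{lemma}
\begin{pf}
Let $f\in L$ and $g_i=y_{i,N}(x)$. Let $d_0=\deg(g_1,\dots,g_t)$, and let $d_i$ be the degree obtained on replacing $g_i$ by $f$. On a projective model of $k(f,g)$ on which these functions are morphisms to $\mathbb P^1$, let $P_i$ and $P$ be the polar divisors of $g_i$ and $f$. By Siu's inequality, a difference $P'-P$ of nef divisors is big if $P'^{\,t}>t\,P'^{\,t-1}P$ (\cite[Theorem 2.2.15]{La}; the proof holds in any characteristic). For $P'=\sum m_iP_i$, the condition reads $d_0>\sum d_i/m_i$. It holds for rational $m_i>td_i/d_0$. A multiple of $P'-P$ is then effective. Our point is generic, and the data are defined over constants, so $h(f)\le\sum m_ih(g_i)$. Hence
\[
h(f)\le t\sum_i(d_i/d_0)\,h(g_i).
\]
As $N\to\infty$, the $d_i$ stay bounded, $d_0$ tends to the volume, and $h(g_i)\to0$.
\end{pf}

Positivity of the volume can be detected at a single point of a specialization.

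\begin{lemma}\label{local}
Let $R_0\subseteq k$ be a subring. Let $R\subseteq\overline L$ be a flat $R_0$-algebra containing the $x_i$, the $\theta_j$ and the coefficients of the frames, with $R\otimes_{R_0}k\to\overline L$ injective. Let $\Omega\subseteq\Omega'$ be valued fields and $\psi:R\to\Omega'$ a homomorphism with $\psi(R_0)\subseteq\Omega$. Suppose that for some $c_i\in V(\Omega)$ the numbers
\[
\delta_i=\|y_i(\psi(x))-c_i\|,\qquad 1\le i\le t,
\]
are $\Q$-linearly independent modulo $\log|\Omega^\times|$. Then $\vol(a_1,\dots,a_t)>0$.
\end{lemma}
\begin{pf}
By approximation we may take $c_i\in\Omega$. Adjoining indeterminates to $R_0$ and $k$, we may assume that $c_i=\psi(\tilde c_i)$ with $\tilde c_i\in R_0$. Extend $\psi|_{R_0}$ to an $\Omega$-valued place of $k$, with ring $\mathfrak o$. By flatness $R\otimes_{R_0}\mathfrak o$ embeds in $\overline L$, so this place and $\psi$ have a common extension to an $\Omega'$-valued place of $\overline L$. Let $\nu$ be its composite with the valuation of $\Omega'$.

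Choose $N_1$ so that the error in \eqref{tail} at $\psi(x)$ is less than all $\delta_i$. For $N\ge N_1$, let $L_N$ be generated over $L$ by $x$, the $\theta_j$, the frames modulo $\pi^{N+1}$ and the $y_{i,N'}(x)$ with $N'\le N$. The values $\nu(y_{i,N_1}(x)-\tilde c_i)$ are independent modulo $\nu(k^\times)$. Let $\Gamma_0$ be the group which they generate together with $\nu(k^\times)$. Thus $(L_{N_1},\nu)$ is a function field over $k$ with equality in Abhyankar's inequality, and its residue field is that of $k$. Such a field is defectless (\cite[Theorem 1.1]{Ku}). So the ramification indices of the extensions $\nu'$ of $\nu|_{L_{N_1}}$ to $L_N$ add up to $[L_N:L_{N_1}]$.

Since \eqref{tail} holds for all frames, $\nu'(y_{i,N}(x)-\tilde c_i)$ depends neither on $\nu'$ nor on $N$. Hence all the $\nu'$ induce the same valuation on $k(y_{1,N}(x),\dots,y_{t,N}(x))$, and its value group is $\Gamma_0\subseteq\nu(L_{N_1}^\times)$. By the fundamental inequality, $L_N$ has degree at least $[L_N:L_{N_1}]$ over this field. Therefore the volume is at least $1/[L_{N_1}:L]$.
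\end{pf}

\begin{remark}\label{points}
We will find the required points as follows. Let $(g_1,\dots,g_d)$ be a finite analytic map from a smooth germ of dimension $d$ over $\Omega$ to $(\mathbb A^d,0)$. It is surjective. So for any small $\eta_i>0$ there is a point near the centre, over an extension of $\Omega$, at which $|g_i|=\eta_i$. If the $\log\eta_i$ are independent modulo $\log|\Omega^\times|$, then by Lemma \ref{Lambda} so are the numbers $\|\Lambda(g_i)\|=\Phi(\eta_i)$. Here each $i$ may have its own parameter $\theta$.
\end{remark}

\section{Analytic relations}

In this section $G$ is defined over a valued field $\Omega$, and $|\theta_j|>1$ for all $j$. Let $X\subseteq G$ be irreducible of dimension $d$, and let $x$ be a smooth point. A pure vector $a$ defines the analytic germ $x'\mapsto a\cdot\log(x'-x)$ on $(X,x)$. Moving $x$ slightly changes this function by a constant. For a split subspace $\Sigma$, the \emph{fibre of $\Sigma$ at $x$} is the common zero germ of these functions, for pure $a\in\Sigma$.

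An ideal $I$ of the local ring has colength at most $c$ if and only if $I+\m^{c+1}$ does. This is a Zariski open condition on the jets of the generators. Cutting by linear forms, we see that the dimension of the fibre is upper semicontinuous in $x$ for the Zariski topology. We write its generic value as $d-\rk_X(\Sigma)$.

If one more function does not raise the rank, then it is constant on the components of the fibres near a general point. So any pure basis of $\Sigma$ contains $\rk_X(\Sigma)$ vectors which already have that rank.

We begin with algebraic subgroups $S$ of the additive group of $G$; these need not be submodules. Let $S^\perp\subseteq\D^n$ be the left subspace spanned by the additive equations of $S$.

\begin{lemma}\label{proper}
If $\Sigma$ is split and $\Delta\Sigma w+\Delta S^\perp=\Delta^n$, then $0$ is isolated in $Z=\{z:\exp z\in S,\ \Sigma\cdot z=0\}$.
\end{lemma}
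\begin{pf}
Let $a$ be the matrix of a pure basis of $\Sigma$, and $b$ a matrix of equations of $S$. Write $I=P\,aw+Qb$ over $\Delta$. Truncate $P$ and $Q$ to Laurent polynomials $P_0$ and $Q_0$, so that the identity still holds modulo $\sigma\Omega[[\sigma]]$. For large $N$ it remains so when $aw$ is truncated after $\tau^{-N}$. Apply the resulting identity to a point $x\in S(\Omega)$ with $y_a(x)=0$. Writing $h(x)=\max h(x_i)$, we obtain from \eqref{tail}
\[
h(x)\le(c_1\epsilon_N+1/p)\,h(x)+c_2,
\]
where $c_1$ depends only on $P_0$ and $c_2$ does not depend on $x$. So these points form a bounded set.

By Lemma \ref{Lambda}, this set contains $\exp Z$. Hence $Z$ lies within a bounded distance of the period lattice. So for a suitable large radius, the part of $Z$ in the closed polydisc of that radius lies in a smaller polydisc. By the maximum principle this part is finite.
\end{pf}

\begin{lemma}\label{linear}
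Let $S$ be connected, let $\Sigma$ be split, and suppose that $\rk_S(\Sigma)<\dim\Sigma$. Then there is a rational $E\neq0$ such that $\phi_E$ vanishes on the fibre of $\Sigma$ at $0\in S$.
\end{lemma}
\begin{pf}
Suppose first that $\Delta\Sigma w\cap\Delta S^\perp=0$. Adding $\dim S-\dim\Sigma$ coordinate forms to $S^\perp$, we reach the hypothesis of Lemma \ref{proper}, and so $\rk_S(\Sigma)=\dim\Sigma$. Hence the intersection contains some $\eta\ne0$.

Let $R\subseteq S^\perp$ be a minimal $\D$-subspace with $\eta\in\Delta R$. Let $r$ be a matrix over $\Omega[\sigma]$ whose rows are a basis of $R$, and write $\eta=\beta r$. Put $u=w^{-1}$ and
\[
Y=\Delta\Sigma+\Delta Ru .
\]
After a permutation of the coordinates, $Y$ has a basis $(I\mid\Theta)$ with $\Theta$ over $\Omega[[\sigma]]$. So $Y$ is the left kernel of $\Xi=\binom{-\Theta}{I}$.

Let $k_0$ be generated by the $\theta_j$ and the coefficients of $r$. The series whose coefficients have bounded inseparable degree over $k_0$ form a skew subfield of $\Delta$. By Lemma \ref{frame}, $Y$ is defined over it, and so is $\Xi$. Fix $j$. Choose an algebraically closed $\kappa\subset\Omega$ containing the other parameters, such that $\theta_j\notin\kappa$ and $k_0$ is algebraic over $\kappa(\theta_j)$. For $t=\theta_j^{1/p^m}$ with $m$ large, the field $K^s=\kappa(t)^{\rm sep}$ contains the coefficients of $r$ and $\Xi$, and the elements $u_l$ of all blocks.

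\begin{claim}
The coefficients of $\Xi$ lie in $\kappa$.
\end{claim}
\begin{pfc}
Let $\iota:K^s\to K^s[[\varepsilon]]$ be the $\kappa$-homomorphism which is the identity modulo $\varepsilon$ and sends $t$ to $t+\varepsilon$. Its fixed field is $\kappa$. We apply $\iota$ coefficientwise to series in $\sigma$, with the rule $\varepsilon\sigma=\sigma\varepsilon^p$. Assume that $\iota\Xi\equiv\Xi$ modulo $\varepsilon^N$, where $N\geq1$, and compute modulo $\varepsilon^{N+1}$. Write $\iota\Xi=\Xi+\Xi_N\varepsilon^N$. We must show that $\Xi_N=0$.

Put $g=ru$ and $\iota g=g+g'$. In the product $ru$, the term $u_l\tau^{-l}$ contributes only coefficients which are $q^l$-th powers in $K^s$. These are fixed by $\iota$ once $q^l>N$. So $g'$ is a polynomial in $\sigma$, with coefficients divisible by $\varepsilon$. Since $\varepsilon\sigma^i=0$ for $p^i>N$, the product $g'\Xi$ is also a polynomial. From $g\Xi=0$ and $\iota g\,\iota\Xi=0$ we get $g\Xi_N\varepsilon^N=-g'\Xi$. Hence $g\Xi_N$ is a matrix over $\D$.

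A basis of $\Sigma$ is fixed by $\iota$, so $\Sigma\,\Xi_N=0$. As $\beta g=\eta u\in\Delta\Sigma$, the left kernel of $g\Xi_N$ contains $\beta$. This kernel is defined over $\D$, so the minimality of $R$ gives $g\Xi_N=0$. Thus $Y\Xi_N=0$. The lower block of $\Xi_N$ is zero, and therefore $\Xi_N=0$.
\end{pfc}

The automorphisms of $K^s$ over $\kappa(t)$ which fix $r$ also fix $\Xi$. They multiply the $j$-th frame by the elements $\mu$ of an open subgroup of $U$ (Lemma \ref{frame}), and so replace $u$ by $u\mu^{-1}$ in block $j$. Since $\Sigma$ is split, $Y$ is stable under right multiplication by these $\mu^{-1}$ in block $j$.

Let $Y_j$ be the projection of $Y$ onto block $j$. Subtracting the identity, we see that $Y_ja\subseteq Y\cap Y_j$ for all small $a\in\Fi$. Comparing dimensions, $Y_j\subseteq Y$ and $Y_j\Fi=Y_j$. This holds for every $j$.

By Lemmas \ref{frame} and \ref{sub}, $Yw\cap\D^n$ is spanned by the rows of some $\phi_E$. It contains $R$, so $E\ne0$. These rows span $\Delta Ew$ over $\Delta$. Hence $\Delta Ru\subseteq\Delta E\subseteq Y$, and so
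\[
\Delta Ew=\Delta(\Sigma\cap E)w+\Delta R .
\]
Now apply Lemma \ref{proper} to the subgroup $\phi_E(S)$ and the subspace $\Sigma\cap E$.
\end{pf}

\begin{proposition}\label{Ax}
For every irreducible $X\subseteq G$ and every split $\Sigma$, there is a rational $E$ with
\[
\rk_X(\Sigma)\ge r_X(E)+\dim\Sigma-\dim(\Sigma\cap E).
\]
\end{proposition}
\begin{pf}
Let $x_0\in X$ be generic over a countable field of definition. Let $W$ be an irreducible representative of a component of the fibre at $x_0$, of dimension $f=d-\rk_X(\Sigma)$. Let $E$ be spanned by the pure $e\in A^n$ for which $\phi_e$ is constant on $W$. The Zariski closure $Z$ of $W$ has dimension at most $d-r_X(E)$. By semicontinuity, all fibres of $\Sigma$ on $Z$ have dimension at least $f$. So it suffices to show that $\rk_Z(\Sigma)=\dim\Sigma-\dim(\Sigma\cap E)$. Translating, and replacing $G$ by $\ker\phi_E$, we may assume that $E=0$.

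Suppose that $e=\rk_Z(\Sigma)<\dim\Sigma$. Choose $e+1$ vectors of a pure basis of $\Sigma$, the first $e$ having rank $e$. Let $g_x=(g'_x,g''_x)$ be the corresponding germs at $x\in Z$. Below, ``generic'' refers to a countable algebraically closed field $k_1$ over which $Z$ and these series are defined.

At a generic $x$, complete $g'_x$ to a system of parameters by linear forms $\lambda$. The function $g''_x$ is constant on each component of a fibre of $g'_x$, and $\lambda$ maps each such component onto a polydisc. So the minimal polynomial $P_x$ of $g''_x$ over $\Omega[[g'_x,\lambda]]$ does not involve $\lambda$. It is convergent, and $g_x$ maps the germ $(Z,x)$ onto the irreducible hypersurface germ $P_x=0$. The construction of $P_x$ commutes with automorphisms of $\Omega$ over $k_1$. Hence each coefficient of $P_x$ is a $p$-power root of a rational function of $x$.

By Baire's theorem, generic points of $Z$ are dense in $W$. Fix one of them, $x_1$, and put $g=g_{x_1}$ and $P=P_{x_1}$. For generic $x\in W$ near $x_1$ we have $g_x=g$, so $P_x=P$ by irreducibility. These points are Zariski dense in $Z$. Therefore $P_x=P$ for \emph{all} generic $x\in Z$. It follows that $P(g(x')-g(x))=0$ for all $x,x'\in Z$ near $x_1$. So the hypersurface $P=0$ meets a small ball around $0$ in an additive subgroup.

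Let $S$ be the algebraic subgroup generated by $Z-x_1$. For large $m$ the sum map $(Z-x_1)^m\to S$ is dominant. So the image of any neighbourhood of $0$ contains a non-empty open subset of $S$. Our $e+1$ linear forms in logarithms send this open set into $P=0$, whence $\rk_S(\Sigma)<\dim\Sigma$. By Lemma \ref{linear}, some $\phi_{E'}$ with $E'\ne0$ is constant on $W$. This contradicts $E=0$.
\end{pf}

\begin{corollary}\label{arcs}
Suppose that there is one block. For $x\in\Omega[[s]]^n$ put $\ell(x_i)=\log(x_i-x_i(0))$. Then
\[
\dim_F\langle\ell(x_i)\rangle-\dim_{\Fi}\langle\ell(x_i)\rangle\le\trd\Omega(x)/\Omega .
\]
\end{corollary}
\begin{pf}
In a counterexample with $n$ minimal, the $\ell(x_i)$ are $F$-independent. Let $X$ be the Zariski closure of $x$, and $\Sigma$ the space of $\Fi$-linear relations among the $\ell(x_i)$. Then $\dim\Sigma>\dim X$. By minimality, $\dim(\Sigma\cap E)\le r_X(E)$ for every proper rational $E$. Proposition \ref{Ax} gives $\rk_X(\Sigma)=\dim X$, so the formal fibre at the generic point $x$ is finite. But it contains the non-constant arc $s'\mapsto x(s+s')$.
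\end{pf}

\section{Constant parameters}

Let $G$ be defined over an algebraically closed field $k'$, and let $X\subseteq G$ be irreducible of dimension $d$. We now consider subspaces $M\subseteq\Fi^n$ which need not be split.

\begin{definition}
The pair $(X,M)$ is \emph{admissible} if $\dim(M\cap E)\le r_X(E)$ for every rational $E\ne\Fi^n$.
\end{definition}

In order to apply the previous section to $M$, we merge the blocks by a specialization.

\begin{notation}\label{spec}
Let $R_1\subset k'$ be a finitely generated $\overline\F_q$-algebra containing the $\theta_j$. Let $\XX$ be a smooth affine model over $R_1$ of a dense open subset of $X$, with geometrically integral fibres. For $\psi:R_1\to\Omega$, let $X_\psi$ be the closure of the fibre of $\XX$.

We call $\psi$ a \emph{Frobenius specialization} if $\Omega$ is a valued field and $\psi(\theta_j)^{q^{m_j}}=\vartheta$ for all $j$, where $|\vartheta|>1$ and the integers $m_j$ increase with $j$, starting from $0$. We then put $x^\sharp=(\bx_j^{q^{m_j}})_j$. The image $X^\sharp$ of $X_\psi$ lies in $(C^\vartheta)^n$, which we regard as \emph{one} block.

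For $\rho\in(\Fi^\times)^J$, let $a\rho$ be the vector obtained from $a$ by multiplying block $j$ by $\rho_j$. We call $\rho$ \emph{generic} if the ratios of its other entries to the first one are algebraically independent over the field generated over $F$ by the entries of a fixed basis of $M$.
\end{notation}

\begin{proposition}\label{merge}
Let $(X,M)$ be admissible. Every dense open subset of $\operatorname{Spec}R_1$ contains a Frobenius specialization such that $(X^\sharp,M\rho)$ is admissible for all generic $\rho$.
\end{proposition}
\begin{pf}
We first show that the infinitely many inequalities of the hypothesis survive specialization.

\begin{claim}\label{unif}
For $\psi$ in a dense open set, $r_{X_\psi}(E)\ge\min(d,\dim(M\cap E))$ for all rational $E$.
\end{claim}
\begin{pfc}
Embed the algebraic closure of $\operatorname{Frac}R_1$ in a valued field, with all $|\theta_j|>1$. Let $\Sigma$ be split, and put $r=\min(d,\dim(M\cap\Sigma))$. By Proposition \ref{Ax} and admissibility, $\rk_X(\Sigma)\ge r$. Choose pure $a_1,\dots,a_r\in\Sigma$ and standard basis vectors $a_{r+1},\dots,a_d$ which together have rank $d$. Near a general point $x$ we have $y_i(x')-y_i(x)=\Lambda(a_i\cdot\log(x'-x))$. By Remark \ref{points} and Lemma \ref{local}, $\vol_X(a_1,\dots,a_d)>0$.

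The error bound $c\epsilon_N$ for volumes is uniform in $\psi$ and in the vectors, since the degree of $X_\psi$ is bounded. Fix $N$ with $\deg(y_{1,N},\dots,y_{d,N})>c\epsilon_N$ on $X$. This degree is the same on $X_\psi$ for $\psi$ in a dense open set, with any extension of $\psi$ to the frames.

Let $E$ be rational and close to $\Sigma$ in the Grassmannian. Then $\dim(M\cap E)\le\dim(M\cap\Sigma)$, and $E$ contains vectors $a'_i\equiv a_i$ modulo $\pi^{N+1}$ for $i\le r$. So
\[
\vol_{X_\psi}(a'_1,\dots,a'_r,a_{r+1},\dots,a_d)>0 .
\]
The $y_{a'_i}(x)$ are limits of functions algebraic over $\phi_E(x)$, with errors as in \eqref{tail}. Hence $r_{X_\psi}(E)\ge r$. The split subspaces form a compact set, so finitely many $\Sigma$ suffice.
\end{pfc}

Invert the elements $\theta_j^{q^i}-\theta_j$, so that the logarithms are defined. The pairs consisting of a point of $\XX$ and $d$ linear forms in the logarithms at that point then form a Noetherian scheme. The loci where the forms generate an ideal of colength at most $c$ are open and increase with $c$. So there is $c_0$ such that the ideal contains $\m^{c_0}$ whenever its colength is finite. By Nakayama's lemma, such an ideal is unchanged when its generators are modified by elements of $\m^{c_0+1}$.

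The image of a dense open subset of $\operatorname{Spec}R_1$ in the space of the $\theta_j$ contains the complement of a hypersurface. This complement contains $(\vartheta^{1/q^{m_j}})_j$ when the gaps between the $m_j$ are large. So we can choose a Frobenius specialization, in the given open set and in that of the Claim, with $q^{m_{j'}-m_j}>c_0$ for $j'>j$.

Let $E\neq\Fi^n$ be rational for $(C^\vartheta)^n$. For $0\ne e\in E$, let $\bar e$ be the first non-zero block of $e$. Let $\gr E$ be the span of these vectors. It is rational for $G$, and $\dim\gr E=\dim E$.

Put $r=r_{X_\psi}(\gr E)$, and choose $r$ vectors $e\in E\cap A^n$ for which the $\phi_{\bar e}$ are algebraically independent on $X_\psi$. At a general point $x$, the functions $\bar e\cdot\log(x'-x)$ are part of a system of parameters consisting of linear forms in the logarithms. If $\bar e$ lies in block $j$, then $e\cdot\log(x'^\sharp-x^\sharp)$ is the $q^{m_j}$-th power of a series congruent to $\bar e\cdot\log(x'-x)$ modulo $\m^{c_0+1}$. So these $r$ functions are also part of a system of parameters, and $r_{X^\sharp}(E)\ge r$.

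Finally, $\gr E$ is a limit of the spaces $E\rho^{-1}$, and $\dim(M\rho\cap E)$ is minimal for generic $\rho$. For such $\rho$ we obtain
\[
\dim(M\rho\cap E)\le\dim(M\cap\gr E)\le r_{X_\psi}(\gr E)\le r_{X^\sharp}(E).
\]
The middle inequality is Claim \ref{unif}, since $\dim(M\cap\gr E)\le d$ by admissibility.
\end{pf}

Extend such a $\psi$ to the frames, and let $\omega^*$ be the image of the first frame. Raising the coefficients of the image of the $j$-th frame to the power $q^{m_j}$ gives a frame $\mu_j\omega^*$ over $\vartheta$. Hence on $X_\psi$
\begin{equation}\label{sharp}
y_a(x)=y_{a\rho}(x^\sharp),\qquad\rho_j=\pi^{m_j}\mu_j .
\end{equation}
By Lemma \ref{frame}, the Galois group of the frames over $\operatorname{Frac}R_1$ is open in $U^J$. So we can, and always will, choose the extension so that $\rho$ is generic.

\begin{proposition}\label{geom}
If $(X,M)$ is admissible and $a_1,\dots,a_d\in M$ are linearly independent, then $\vol_X(a_1,\dots,a_d)>0$.
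\end{proposition}
\begin{pf}
We may assume that the $a_i$ span $M$. By Propositions \ref{merge} and \ref{Ax}, $\rk_{X^\sharp}(M\rho)=d$. So at a general point $x$ of $X_\psi$, the functions $g_i=a_i\rho\cdot\log(x'^\sharp-x^\sharp)$ define a finite map. By \eqref{sharp}, $y_i(x')-y_i(x)=\Lambda(g_i(x'))$. Apply Remark \ref{points} and Lemma \ref{local}, with $R_0$ generated over $R_1$ by the frames and $R=\OO(\XX)\otimes_{R_1}R_0$.
\end{pf}

\begin{corollary}\label{const}
Let $\LL$ be a height field whose field of constants $k$ contains the $\theta_j$. Let $x\in G(\LL)$, with $n>0$, and assume that the coordinates in each block are $A$-linearly independent modulo $k$. Then the space of relations of $x$ has dimension less than $\trd k(x)/k$.
\end{corollary}
\begin{pf}
Take a counterexample with $n$ minimal. Let $X$ be the locus of $x$ over $k$ and $M$ the space of relations. Then $\dim M\ge\dim X\geq1$. By minimality, applied to the points $\phi_E(x)$, the pair $(X,M)$ is admissible. By Proposition \ref{geom} and Lemma \ref{Siu}, $x$ is constant, which is absurd.
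\end{pf}

Corollaries \ref{arcs} and \ref{const} have a common form. In both we have algebraically closed fields $\kappa\subseteq\LL$ with $\theta_j\in\kappa$, a $\kappa$-subalgebra $\OO$ of $\LL$, and maps $\ell_j$ from $\OO$ to an $\Fi$-vector space. The map $\ell_j$ is $A$-linear for $C^{\theta_j}$ and has kernel $\kappa$. For all finite tuples $\bx_j$ from $\OO$,
\begin{equation}\label{Sch}
\sum_j\dim_F\langle\ell_j(\bx_j)\rangle-\dim_{\Fi}\langle\ell(x)\rangle\le\trd\kappa(x)/\kappa .
\end{equation}
In the first case $\OO$ is the valuation ring of $\overline{\Omega((s))}$, each finite subset of which lies in some $\Omega[[s']]$. In the second, $\OO=\LL$ and $\ell=w$.

\begin{lemma}\label{predim}
Assume \eqref{Sch}. Let $X\subseteq G$ be irreducible of dimension $d$, defined over an algebraically closed $K'\subseteq\LL$ with $\trd K'\kappa/\kappa$ finite. Let $x^{[\mu]}\in X(\OO)$ be a family of points, each generic over $K'$. For each $\mu$, let $M_\mu$ have dimension $d+1$, with $(X,M_\mu)$ admissible. Suppose that all the spaces $M_\mu\cdot\ell(x^{[\mu]})$ lie in one finite-dimensional space $V_0$. Then $\ell(x^{[\mu]})$ takes only countably many values.
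\end{lemma}
\begin{pf}
For a finite set $B$ of these points, the integer
\[
\partial(B)=\trd K'\kappa(B)/\kappa+\dim_{\Fi}(V_0+\langle\ell(B)\rangle)-\sum_j\dim_F\langle\ell_j(B)\rangle
\]
is non-negative. Choose $B$ with $\partial(B)$ minimal, and let $x=x^{[\mu]}$. Let $E$ be spanned by the pure $e\in A^n$ such that $e\cdot\ell(x)$ lies in the $F$-span of $\ell_j(B)$, where $j$ is the block of $e$. Then $\phi_E(x)$ is algebraic over $\kappa(B)$.

When $x$ is added to $B$, the first term of $\partial$ grows by at most $d-r_X(E)$, because $x$ is generic in $X$. The second grows by at most $n-\dim(E+M_\mu)$. The sum which is subtracted grows by $n-\dim E$. So $\partial$ grows by at most $\dim(M_\mu\cap E)-r_X(E)-1$. By admissibility and the choice of $B$, we have $E=\Fi^n$. Thus the entries of $\ell(x)$ lie in the $F$-span of $\ell(B)$, which is countable.
\end{pf}

\section{A variable parameter}

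We now let one parameter vary. Let $k$ be algebraically closed, let $0\in J$ and $n_0>0$, and assume that $\theta_j\in k$ for $j\ge1$, while $\theta=\theta_0$ is transcendental over $k$. In this section $\omega$ is the frame over $\theta$. Let $X\subseteq G$ be irreducible of dimension $d$ over $k'=\overline{k(\theta)}$, with generic point $x$. Volumes are taken in $L=k(\theta,x)$, which has transcendence degree $d+1$ over $k$.

\begin{proposition}\label{arith}
Assume that the coordinates of $\bx_0$ are $A$-linearly independent. Let $(X,M)$ be admissible, and let $a_1,\dots,a_{d+1}$ be a basis of $M$. Then $\vol(a_1,\dots,a_{d+1})>0$.
\end{proposition}
\begin{pf}
Suppose that the volume is zero. Choose a finite extension $K_1$ of $k(\theta)$ over which $X$ is defined. By Lemma \ref{frame}, we may enlarge $K_1$ so that, for some $N_0$, it contains $\omega$ modulo $\pi^{N_0+1}$ and the Galois group of $\omega$ over $K_1$ is $U_{N_0}$. We distinguish two cases.

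\medskip
{\bf Case A:} $\bx_0$ is not algebraic over $k(\theta)$. The idea is that the image of $(y_1,\dots,y_{d+1})$ does not move with $\theta$, and so must be invariant under the monodromy of $\omega$.

The field $K_1$ is separable over $k(t)$, for some $t=\theta^{1/p^m}\in K_1$. In Notation \ref{spec}, take $R_1\subset K_1$ containing $\omega$ modulo $\pi^{N_0+1}$ and \'etale over $R_0'[t]$. Here $R'_0\subset k$ is finitely generated, and $R_1\otimes_{R'_0}k$ is a domain with fraction field $K_1$. Take $\psi$ and $\rho$ as in Proposition \ref{merge} and \eqref{sharp}, with $\bx_0$ non-constant on $X_\psi$. Thus $\psi(\theta)=\vartheta$ and $\psi(\omega)=\omega^*$.

The variety $\XX_\Omega=\XX\otimes_{R'_0}\Omega$ has dimension $d+1$ and is smooth over the $t$-line. Let $R_0$ be generated over $R'_0$ by the frames with $j\ge1$, and let $R$ be generated over $\OO(\XX)\otimes_{R'_0}R_0$ by the $\omega_l$. By the choice of $N_0$, $R$ is the ring of the full \'etale tower of frames above level $N_0$, and $R\otimes_{R_0}k$ is a domain. So Lemma \ref{local} gives:

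\begin{itemize}
\item[$(*)$] If $\Omega_1\supseteq\Omega$ and $c\in V(\Omega_1)^{d+1}$, there is no point of $\XX_\Omega$ over an extension of $\Omega_1$, with any frame above level $N_0$, at which the $d+1$ numbers $\|y_i-c_i\|$ are independent modulo $\log|\Omega_1^\times|$.
\end{itemize}

Let $x_*$ be a general point of $X_\psi$, and let $z$ be an analytic function on $X_\psi$ near $x_*$ with $\exp z(x')=x'^\sharp$. For $\mu\in U$, let $\rho_\mu$ be $\rho$ with the entry $\rho_0=1$ replaced by $\mu$. Put
\[
f_\mu=(a_i\rho_\mu\cdot z)_{i\le d+1},\qquad f=f_1 .
\]
With the frame $\mu\omega^*$ in block $0$, we have $(y_i)_i=\Lambda(f_\mu)$. Let $g_\mu$ consist of the first $d$ coordinates of $f_\mu-f_\mu(x_*)$, and let $g=g_1$. By Proposition \ref{Ax}, $g$ is finite at $x_*$.

Choose a small $\eta\in|\Omega^\times|\setminus|\RR|$, and an affinoid neighbourhood $B$ of $x_*$ which $g$ maps finitely onto the closed polydisc of radius $\eta$. Near $x_*$ we identify $\XX_\Omega$ with $D\times B$, where $D$ is a small closed disc around $t_*=\psi(t)$. Let $D_N$ be the component of $(t_*,\omega^*)$ in the cover of $D$ by frames modulo $\pi^{N+1}$. Let $\Gamma\subseteq U$ be the closed subgroup of those $\mu$ for which $(t_*,\mu\omega^*)\in D_N$ for all $N$.

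\begin{claim}
However small $D$ is, the group $\Gamma$ is uncountable.
\end{claim}
\begin{pfc}
Since $U$ is a torsion-free pro-$p$ group, it suffices to show that $\Gamma\ne1$. If $\Gamma=1$, all the covers split over $D$. They then split over the corresponding disc in the $\theta$-line, as $t\mapsto\theta$ is purely inseparable. So the $\omega_l$ are analytic functions of $\theta$, and so are the $b_{l+1}=\omega_{l+1}-\theta\omega_l$. We have $\omega_l=b_l^q$ and $b_{l+1}^q-b_{l+1}=\theta\omega_l$, whence $db_{l+1}/d\theta=-\omega_l$. But $|\omega_l|=|\vartheta|^l$, while $|b_{l+1}|=|\vartheta|^{(l+1)/q}$. For large $l$ this contradicts Cauchy's inequality.
\end{pfc}

Fix a large $N_1\geq N_0$ and then shrink $D$, so that $D_{N_1}=D$ and the following hold. First, for $\mu\in\Gamma\subseteq U_{N_1}$ we have $|g_\mu-g|<\eta$ on $B$. Then $g_\mu$ is also finite onto the polydisc, and $f_\mu(B)$ is a closed hypersurface $P_\mu=0$ in the product of a polydisc and a line. Second, for $N\ge N_1$ the value of $y_i$ at a point of $D_N\times B$ differs by less than $\Phi(\eta)$ from its value at the corresponding point of $\{(t_*,\omega^*)\}\times B$. This is possible by \eqref{tail} and the continuity of $y_{i,N_1}$.

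\begin{claim}\label{same}
For every $\mu\in\Gamma$ there is $v\in\RR^{d+1}$ such that $P_\mu(f+v)=0$ near $x_*$.
\end{claim}
\begin{pfc}
Let $B_1\subset\{|g|<\eta\}$ be a small polydisc around $x_*$. Regard its Gauss point as a point $x^\circ$ over a valued field $\Omega_1$, and put $c=\Lambda(f(x^\circ))$. Let $0<\delta<\Phi(\eta)$, with $\delta\notin\log|\Omega_1^\times|$. By Remark \ref{points}, there is a point $x'\in B(\Omega_2)$ near $x^\circ$, over an extension $\Omega_2$, such that the numbers $\delta_i=\|y_i(x')-c_i\|$, $i\le d+1$, are less than $\delta$, and $\delta_1,\dots,\delta_d,\delta$ are independent modulo $\log|\Omega_1^\times|$.

Choose $N\geq N_1$ so that the error in \eqref{tail} on $D_N\times B$ is less than $\delta_1,\dots,\delta_d$. Let $Z\subset(D_N\times B)_{\Omega_2}$ be defined by the $d$ analytic equations
\[
y_{i,N}^{q^N}=y_{i,N}(x')^{q^N},\qquad i\le d .
\]
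On $Z$ we have $\|y_i-c_i\|=\delta_i$ for $i\le d$. Where $|g|=\eta$, one of these $d$ norms equals $\Phi(\eta)$, by Lemma \ref{Lambda} and the choice of $\eta$ and $D$. So $Z$ lies over a strictly smaller polydisc, and is therefore finite over $D_N$. An irreducible component $Z_0$ of $Z$ through $(t_*,\omega^*,x')$ has dimension at least $1$. Hence it maps onto the smooth connected curve $D_N$.

By $(*)$, the continuous function $\|y_{d+1,N}-y_{d+1,N}(x^\circ)\|$ omits the value $\delta$ on the connected Berkovich space $Z_0$. It is less than $\delta$ at our initial point, hence everywhere. A point of $Z_0$ above $(t_*,\mu\omega^*)$ now gives $x''\in B(\Omega_2)$ with $\|\Lambda(f_\mu(x'')-f(x^\circ))\|<\delta$.

By Lemma \ref{Lambda}, $f(x^\circ)+v_\delta$ lies within $\Phi^{-1}(\delta)$ of the hypersurface $P_\mu=0$, for some $v_\delta$ in a fixed bounded subset of $\RR^{d+1}$. Let $\delta\to0$. By local compactness, $P_\mu(f(x^\circ)+v)=0$ for some $v\in\RR^{d+1}$. Since $v$ is defined over $\Omega$ and $x^\circ$ is the Gauss point, $P_\mu(f+v)$ vanishes on $B_1$.
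\end{pfc}

Let $x(s)$ be the arc through $x_*$ with local coordinates $(\beta_1s,\dots,\beta_ds)$, where the $\beta_i$ lie in a valued field $\Omega'$ and are algebraically independent over $\Omega$. No non-zero germ over $\Omega$ vanishes on it. By Claim \ref{same} and the finiteness of $f_\mu$, there is an arc $x^{[\mu]}$ in $B$, over a finite extension of $\Omega'[[s]]$, with
\[
f_\mu(x^{[\mu]})=f(x(s))+v .
\]
As $g$ and $g_\mu$ are finite, no non-zero germ over $\Omega$ vanishes on $x^{[\mu]}$ either. In particular, $x^{[\mu]\sharp}$ is generic in $X^\sharp$ over $\Omega$. Removing constant terms, we get
\[
a_i\rho_\mu\cdot\ell(x^{[\mu]\sharp})=a_i\rho\cdot\ell(x(s)^\sharp),\qquad i\le d+1 .
\]
For all but countably many $\mu$, the vector $\rho_\mu$ is generic, so $(X^\sharp,M\rho_\mu)$ is admissible. By Lemma \ref{predim} and Corollary \ref{arcs}, two distinct $\mu,\mu'\in\Gamma$ give the same vector $\ell(x^{[\mu]\sharp})$.

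Let $M_0$ be the projection of $M$ onto block $0$. Subtracting the equations for $\mu$ and $\mu'$, we find that $M_0\cdot\ell(x^{[\mu]\sharp})=0$. So $M_0\cdot z$ is constant near the centre of this arc, and $\rk_{X^\sharp}(M_0)=0$. By Proposition \ref{Ax}, $M_0$ lies in a rational $E$ with $r_{X^\sharp}(E)=0$, and we may take $E$ inside block $0$. The sum of $E$ and the other blocks contains $M$, which has dimension $d+1$. By admissibility this sum is $\Fi^n$. So $E$ is all of block $0$, and $\bx_0$ is constant on $X_\psi$, a contradiction.

\medskip
{\bf Case B:} $\bx_0=\gamma$ is algebraic over $k(\theta)$. Then $\gamma$ has coordinates in $K_1$. By Proposition \ref{geom} over $k'$, the number $\deg(\theta,y_{1,N}(x),\dots,y_{d,N}(x))$ has a positive limit. For large $N$, let $k_N$ be the algebraic closure of $k(y_{1,N}(x),\dots,y_{d,N}(x))$. Then $\overline L=\overline{k_N(\theta)}$, and its Weil height is
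\[
h_N(f)=\frac{\deg(f,y_{1,N}(x),\dots,y_{d,N}(x))}{\deg(\theta,y_{1,N}(x),\dots,y_{d,N}(x))}.
\]
This is bounded in $N$ for each $f$. So $\overline L$ embeds diagonally in the height field $\LL$ given by the $h_N$ and a non-principal ultrafilter. The vectors $a_1,\dots,a_d$ are relations of $x$ in $\LL$ by construction. So is $a_{d+1}$, because the volume is zero.

For $\mu\in U_{N_0}$, choose automorphisms $\alpha_N$ of $\overline L$ over $k_NK_1$ which send $\omega$ to $\mu\omega$. They exist because $k_N$ and $k'$ are linearly disjoint over $k$, and they preserve $h_N$. The point $x^{[\mu]}=(\alpha_Nx)_N\in X(\LL)$ is generic over $k'$. For $a=(\ba_j)_j\in M$ it satisfies
\begin{equation}\label{conj}
\sum_{j\ge1}\ba_j\cdot w(\bx_j^{[\mu]})=-\mu\,\ba_0\cdot w(\gamma).
\end{equation}

We claim that $\ba_0\cdot w(\gamma)=0$. This is clear if $J=\{0\}$. Otherwise, project $X$ and $M$ onto the blocks $j\ge1$. By admissibility $M$ meets block $0$ trivially, so its projection has dimension $d+1$. The projected pair is admissible, as one sees by adding block $0$ to a rational subspace. By Lemma \ref{predim} and Corollary \ref{const}, the left side of \eqref{conj} is the same for two distinct values of $\mu$. This proves the claim.

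By Lemma \ref{Baker}, $\ba_0=0$ for all $a\in M$. So $M$ lies in a proper rational subspace, which contradicts admissibility.
\end{pf}

\begin{corollary}\label{var}
Let $\LL$ be a height field with field of constants $k$. Suppose that $\theta_0\notin k$, that $\theta_j\in k$ for $j\ge1$, and that $n_0>0$. Let $x\in G(\LL)$. Assume that the coordinates of $\bx_0$ are $A$-linearly independent, and that those of each other block are $A$-linearly independent modulo $k$. Then the space of relations of $x$ has dimension less than $\trd k(\theta_0,x)/k$.
\end{corollary}
\begin{pf}
Take a counterexample with $n$ minimal. Let $X$ be the locus of $x$ over $\overline{k(\theta_0)}$, let $d=\dim X$, and let $M$ be a space of relations of dimension $d+1$. Let $E$ be rational, non-zero and proper. If $E$ meets block $0$ non-trivially, minimality applies to $\phi_E(x)$. If not, Corollary \ref{const} applies. In both cases
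\[
\dim(M\cap E)\le\trd k(\theta_0,\phi_E(x))/k-1=r_X(E).
\]
So $(X,M)$ is admissible. By Proposition \ref{arith} and Lemma \ref{Siu}, $\theta_0$ is a constant, a contradiction.
\end{pf}

\section{Unlikely intersections}

We return to an algebraically closed field $K\supseteq\F_q(\theta)$ and to $C=C^\theta$. Completing $\theta$ to a transcendence basis, write $K=\overline{\kappa(\theta)}$ with $\kappa$ algebraically closed and $\theta\notin\kappa$. Let $h$ be the Weil height with $h(\theta)=1$, and put $\hat h(x)=\sum\hat h(x_i)$ on $C^n$. Let $(C^n)^{[m]}$ be the union of the special subvarieties of codimension at least $m$. By Lemma \ref{sub}, it consists of the points $x$ with $\phi_e(x)=0$ for $m$ independent vectors $e\in A^n$.

\begin{theorem}\label{main}
Let $X\subseteq C^n$ be irreducible of dimension $d$, and not contained in a proper special subvariety. There is $\epsilon>0$ such that the set of points of $X(K)$ of the form $x'+x''$, with $x'\in(C^n)^{[d+1]}$ and $\hat h(x'')\le\epsilon$, is not Zariski dense in $X$.
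\end{theorem}
\begin{pf}
Suppose not. Then some ultrapower $K^*$ contains a point $x=x'+x''$ which is generic in $X$ over $K$, with $x'$ in the ultrapower of $(C^n)^{[d+1]}$ and $\hat h(x'')$ infinitesimal. By hypothesis, $\phi_e(x)\ne0$ for all non-zero $e\in A^n$.

We first sort the coordinates by height. For $e\in A^n$, let $H(e)=\max(1,\hat h(\phi_e(x)))$, a hyperreal number. The $e$ for which $H(e)$ has at most a given order of magnitude form a direct summand of $A^n$. So after a change of coordinates in $\mathrm{GL}_n(A)$ we can write $x=(\bx_0,\dots,\bx_s)$, with $\bx_0$ possibly empty, so that $H(e)$ has the order of magnitude of $H_j$ for every non-zero $e$ in block $j$. Here $H_0=1$, the ratios $H_{j+1}/H_j$ are infinite, and we take the $H_j$ to be nonstandard powers of $q$.

Let $\LL\subseteq K^*$ be the height field defined by $h/H_s$, with field of constants $k$. Put
\[
Q_j=H_s/H_j=q^{m_j},\qquad\theta_j=\theta^{Q_j},\qquad\tilde x=(\bx_j^{Q_j})_j .
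\]
Raising to the power $Q_j$ is an automorphism of $K^*$. We apply it to a fixed frame over $\theta$ to obtain a frame over $\theta_j$. The $\theta_j$ are algebraically independent over $\F_q$, since distinct monomials in them have distinct degrees in $\theta$. We have $\theta_0\in\LL\setminus k$ and $\theta_j\in k$ for $j\ge1$. The point $\tilde x$ has coordinates in $\LL$. By the choice of the blocks, it satisfies the independence hypotheses of Corollary \ref{var}, or those of Corollary \ref{const} if $\bx_0$ is empty.

\begin{claim}
$\trd k(\theta_0,\tilde x)/k\le d+1$.
\end{claim}
\begin{pfc}
Let $K_j=K(\bx_0,\dots,\bx_{j-1})$ and $d_j=\trd K_{j+1}/K_j$, so that $\sum d_j=d$. Then $\bx_j^{Q_j}$ has transcendence degree $d_j$ over $K_j^{Q_j}$. For $j\ge1$, each element of $K_j$ has height $O(H_{j-1})$, so $K_j^{Q_j}\subseteq k$. The field $K^{Q_0}$ is algebraic over $k(\theta_0)$.
\end{pfc}

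\begin{claim}
The point $\tilde x$ has $d+1$ independent relations in $V(\LL)$.
\end{claim}
\begin{pfc}
Work first at one index of the ultrapower. We have $w(\bx_j^{Q_j})=T^{m_j}w(\bx_j)$, where the left side refers to $\theta_j$. Take $d+1$ independent vectors $e$ with $\phi_e(x')=0$, and multiply block $j$ of each by $T^{-m_j}$. The resulting vectors span a subspace of $\Fi^n$. Choose a basis of it in $\F_q[[\pi]]^n$ which has the identity matrix as a submatrix of size $d+1$. For a vector $a$ of this basis, $y_a(\tilde x)$ only involves $x''$. Since $Q_j\le H_s$, its norm for $h/H_s$ is $O(\hat h(x''))$.

By compactness these bases converge along the ultrafilter, and the limit vectors are independent. Each $y_{a,N}$ depends only on $a$ modulo $\pi^{N+1}$, and \eqref{tail} is uniform in the index. So the limit vectors are relations of $\tilde x$.
\end{pfc}

The two claims contradict Corollary \ref{var} or Corollary \ref{const}.
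\end{pf}

\begin{corollary}\label{ZP}
Every irreducible subvariety $X$ of $C^n$, over any algebraically closed field $K\supseteq\F_q(\theta)$, has only finitely many maximal atypical subvarieties. If $X$ is not contained in a proper special subvariety, their union is not Zariski dense in $X$.
\end{corollary}
\begin{pf}
We use the customary reductions (cf. \cite{BMZ}, \cite{HP}), and begin with the second assertion. Suppose that the atypical subvarieties $Y$ are dense. We may assume that they all have the same dimension $f$, and that the same $f$ coordinates are algebraically independent on each of them. Let $\zeta$ be a generic value of these coordinates over $K$. The fibres $Y_\zeta$ lie in $(C^n)^{[d-f+1]}$, where $d=\dim X$, and their union is dense in $X_\zeta$. Each component of $X_\zeta$ has dimension $d-f$. It contains a generic point of $X$ over $K$, so it lies in no proper special subvariety. This contradicts Theorem \ref{main} over $\overline{K(\zeta)}$.

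For the first assertion, let $\langle Y\rangle$ be the smallest special subvariety containing $Y$, and call $\dim\langle Y\rangle-\dim Y$ the defect of $Y$. Call $Y\subseteq X$ optimal if every strictly larger irreducible subvariety of $X$ has larger defect. Up to a torsion translation, $\langle X\rangle$ is a power of $C$, and an optimal $Y\ne X$ is atypical in it. So these $Y$ lie in a proper closed subset of $X$, and each is optimal in a component of that subset. By induction on $\dim X$, there are only finitely many optimal subvarieties. Finally, $Y$ is atypical exactly when its defect is less than $n-\dim X$. Hence every maximal atypical subvariety is optimal.
\end{pf}

\end{document}
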